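\documentclass{scrartcl}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{alphThm}{Theorem}
\renewcommand{\thealphThm}{\Alph{alphThm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{recollect}[thm]{Recollections}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\FJ}{\mathcal{FJ}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbS}{\mathbb{S}}
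\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\catperf}{\mathrm{Cat}^{\mathrm{perf}}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\triv}{triv}
\DeclareMathOperator{\fgt}{fgt}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Ax}{Ax}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Comm}{Comm}
\DeclareMathOperator*{\colim}{colim}

\title{A Bass-Heller-Swan decomposition for graphs of categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the twisted Bass-Heller-Swan decomposition of Kirstein and Kremer from mapping tori to coequalisers of stable $\infty$-categories.
For a group acting on a tree, we split the resulting $\Nil$-term into pieces which only involve stabilisers of long segments.
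Under a chain condition weaker than acylindricity, we identify it with a sum of twisted $\Nil$-terms, one for each orbit of oriented axes.
As an application, we show that the $K$-theoretic Farrell-Jones conjecture passes to amalgamated products and HNN extensions over virtually polycyclic subgroups.
\end{abstract}

\tableofcontents

\section{Introduction}

Algebraic $K$-theory does not commute with gluing, and $\Nil$-terms record the difference.
The first instance is the theorem of Bass-Heller-Swan \cite{BHS64} on Laurent polynomial rings.
Kirstein-Kremer \cite[Theorem A]{KK24} prove the following form of it.
If $\alpha$ is an exact endofunctor of an idempotent complete stable $\infty$-category $\cC$ with mapping torus $\cC_{h\bbN}$, then every localising invariant $E$ satisfies
\begin{equation}\label{eq:KK}
    E(\cC_{h\bbN}) \simeq E(\cC)_{h\bbN} \oplus NE_\alpha(\cC) \oplus \overline{NE}_\alpha(\cC).
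\end{equation}
A hermitian decomposition theorem over the circle has since appeared in \cite{CDH26}.

Two questions arise when the circle is replaced by a graph.
The first is whether there still is a splitting.
For the $K$-theory of discrete rings this is the subject of Waldhausen's work on generalised free products and Laurent extensions \cite{Wal78}, whose hypotheses were weakened by Vogel \cite{Vog19}.
Land-Tamme \cite{LT23} treat amalgamated products of ring spectra and all localising invariants.
The second question is whether the new $\Nil$-terms can be expressed through those in \eqref{eq:KK}.
Davis-Khan-Ranicki \cite{DKR11} do this for groups acting on a line, and Lafont-Ortiz \cite{LO09} and Knopf \cite{Kno19} for acylindrical amalgams.
The last two results go through the Farrell-Jones conjecture.

This article addresses both questions for localising invariants.
Our answer to the second one is algebraic and does not use the Farrell-Jones conjecture, so that we can deduce new cases of the conjecture from it.

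\subsection*{Main results}

Summing over edges and vertices turns a graph of categories into a pair of exact functors $\alpha, \beta \colon \cA \to \cB$, and its colimit into their coequaliser.
Write $\alpha^R$ for the right adjoint of $\Ind(\alpha)$.
We call $\alpha$ \textit{pure} if the unit $\id \to \alpha^R\alpha$ has a retraction, and then write $\alpha^R \alpha \simeq \id \oplus M_\alpha$.
A colimit preserving endofunctor $M$ of $\Ind(\cA)$ has a $\Nil$-term $NE(\cA;M)$, built from nilpotent maps $x \to Mx$ (Construction~\ref{cons:nil}).

\begin{alphThm}\label{thm:A}
    Let $\cQ$ be the coequaliser of $\alpha, \beta \colon \cA \to \cB$ in $\catperf$ and let $E$ be a localising invariant.
    In the following two cases the assembly map $\cofib(E(\alpha) - E(\beta)) \to E(\cQ)$ is the inclusion of a direct summand.
    \begin{enumerate}
        \item If $\beta$ is fully faithful, the complement is $NE(\cA; \beta^R \alpha) \oplus NE(\cA; \alpha^R \beta)$.
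        \item If $\alpha$ and $\beta$ are pure, the complement is $NE(\cA \oplus \cA; M)$, where
        \[ M(x,y) = (\alpha^R\beta x \oplus M_\alpha y,\ M_\beta x \oplus \beta^R \alpha y). \]
    \end{enumerate}
\end{alphThm}

The case $\beta = \id$ of (1) is \eqref{eq:KK}.
The matrix in (2) is the one used by Waldhausen and Vogel for rings.
It is not enough to assume that one of the two functors is pure (Example~\ref{ex:sharp}).

Our central result computes the $\Nil$-term in (2) for a group $G$ acting on a tree $T$ and a category $\cC$ with $G$-action.
An \textit{axis} is an oriented line $\ell \subseteq T$ which is translated nontrivially by some element of $G$.
Denote the set of axes by $\Ax(T)$, the pointwise stabiliser of $\ell$ by $G_\ell$, and a forward translation of minimal length by $g_\ell$.
The stabiliser of $\ell$ as an oriented line is then $G_\ell \rtimes \langle g_\ell \rangle$.
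A \textit{step} is a pair $(I,g)$, where $g$ translates an axis forward and $I$ is a segment of this axis.
It gives an endofunctor of $\Ind(\cC_{hG_I})$,
\[ M_{I,g} = \mathrm{ind}_{G_I \cap G_{gI}}^{G_I} \circ \mathrm{res}^{G_{gI}}_{G_I \cap G_{gI}} \circ g. \]
We call the action \textit{tame} if along every increasing sequence of segments the stabilisers are eventually constant.
Finally, put
\[ H^G(T; E, \cC) = \cofib\Big( \bigoplus_{e \in T^1/G} E(\cC_{hG_e}) \to \bigoplus_{v \in T^0/G} E(\cC_{hG_v}) \Big), \]
where the map is the difference of the two induction maps.

\begin{alphThm}\label{thm:B}
    Let $G$ be a countable group acting on a countable tree $T$, let $\cC$ be a perfect category with $G$-action, and let $E$ be a localising invariant preserving filtered colimits.
    \begin{enumerate}
        \item For every $k \ge 1$ there is a set $W$ of steps with segments of length $k$, independent of $E$ and $\cC$, such that
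        \[ E(\cC_{hG}) \simeq H^G(T;E,\cC) \oplus \bigoplus_{(I,g) \in W} NE(\cC_{hG_I}; M_{I,g}). \]
        \item If the action is tame, then
        \[ E(\cC_{hG}) \simeq H^G(T;E,\cC) \oplus \bigoplus_{\ell \in \Ax(T)/G} NE_{g_\ell}(\cC_{hG_\ell}). \]
    \end{enumerate}
\end{alphThm}

The summands in (2) are $\Nil$-terms of automorphisms as in \eqref{eq:KK}.
The two terms in that formula correspond to the two orientations of the line on which $\bbZ$ acts.
Actions on a line and acylindrical actions are tame, and so are many others (Example~\ref{ex:tame}).
Part (1) makes no assumption on the action.

\subsection*{Applications}

Let $\FJ$ be the class of groups satisfying the $K$-theoretic Farrell-Jones conjecture with coefficients in stable $\infty$-categories and with finite wreath products, as studied by Bunke-Kasprowski-Winges \cite{BKW21}.

\begin{alphThm}\label{thm:C}
    Let $G$ act on a tree with all vertex stabilisers in $\FJ$.
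    Then $G \in \FJ$ under either of the following conditions.
    \begin{enumerate}
        \item For some $k \ge 1$, the stabilisers of all segments of length $k$ are locally virtually polycyclic.
        \item The action is tame and the stabilisers of all axes lie in $\FJ$.
    \end{enumerate}
    In particular, $\FJ$ is closed under amalgamated products and HNN extensions over abelian or virtually polycyclic subgroups.
\end{alphThm}

To our knowledge, this is new already for amalgams $A *_\bbZ B$.
The closest earlier results are Knopf's theorem \cite{Kno19}, in which long segments have finite stabilisers, and the theorems of Gandini-Meinert-R\"uping \cite{GMR15} and Wu \cite{Wu15}, in which the \textit{vertex} groups are abelian or virtually cyclic.
These papers work with coefficients in additive categories and also cover $L$-theory, about which we prove nothing.
A version of (1) with no hypothesis on the vertex stabilisers is Corollary~\ref{cor:relative}.

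\subsection*{Outline of the proof}

For Theorem~\ref{thm:A} we present $\cQ$ as a Verdier quotient of a lax coequaliser and compute the kernel.
This is the strategy of \cite{Wal78,LT23,KK24}.

For Theorem~\ref{thm:B} we do not pass to the quotient graph, but apply Theorem~\ref{thm:A} equivariantly to the tree itself.
The kernel is then the category of finitely supported representations of the quiver of non-backtracking paths in $T$.
Its $\Nil$-term is unchanged by passing to the line quiver, and the contribution of any orbit of arrows can be split off.
Both moves have precedents in the $K$-theory of discrete rings.
The first is the cyclic invariance of \cite{DKR11} and \cite[Theorem 4]{Vog19}.
The second is Lazard elimination \cite{Reu93}, and corresponds to Vogel's decomposition of the $\Nil$-term of a sum of flat bimodules over primitive cyclic words \cite[Theorem 5]{Vog19}.
A cyclic word still comprises many orbits of paths.
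We eliminate these one at a time and show that nothing is left in the limit.
Each remaining piece comes from an HNN extension of the stabiliser of a segment.
For tame actions, alternating the two moves terminates in the axes.

\subsection*{Structure of the article}

\S\ref{sec:recollections} sets up equivariant categories and their $\Nil$-terms.
Theorem~\ref{thm:A} is proved in \S\ref{sec:coequalisers}.
We study quivers in \S\ref{sec:quivers} and \S\ref{sec:elimination}, and deduce Theorem~\ref{thm:B} in \S\ref{sec:trees}.
The proof of Theorem~\ref{thm:C} occupies \S\ref{sec:FJ}, and \S\ref{sec:examples} collects examples.

\subsection*{Conventions}

\begin{itemize}
    \item Categories are $\infty$-categories. \textit{Perfect} means small, stable and idempotent complete, and $\catperf$ is the category of these. Verdier quotients are idempotent completed.
    \item Mapping spectra are written $\hom$, and $K$-theory is nonconnective.
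    \item Groups act on trees without inversions. A \textit{segment} is a finite oriented geodesic with at least one edge.
\end{itemize}

\section{Recollections on equivariant categories and Nil-terms}\label{sec:recollections}

\begin{recollect}[$G$-categories]\label{rec:equivariant}
    For a discrete group $G$, a \textit{$G$-category} is a functor $BG \to \catperf$.
    Functors, transformations and retractions between $G$-categories are understood to be equivariant.
    An adjoint of an equivariant functor is canonically equivariant.
    Full faithfulness and generation are tested on underlying categories, and so is the property of being a \textit{Karoubi sequence}, that is, of being the inclusion of a thick subcategory followed by the projection to the quotient.

    A \textit{localising invariant of $G$-categories} is a functor $F$ to a stable category which preserves zero objects and takes Karoubi sequences to fibre sequences.
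    It is \textit{finitary} if its target is cocomplete and it preserves filtered colimits.
    For $G = 1$ these are the usual notions.

    For a homomorphism $\pi \colon H \to G$ let $\pi_!$ be left adjoint to the restriction $\pi^*$.
    If $G = 1$, this is $(-)_{hH}$.
    There is a projection formula $\pi_!\cD \otimes \cC \simeq \pi_!(\cD \otimes \pi^*\cC)$.
    Let $\Phi$ be either $\pi_!$ or $- \otimes \cC$.
    Then $\Ind \circ \Phi \simeq \widehat{\Phi} \circ \Ind$, where $\widehat{\Phi}$ is the right Kan extension $\pi_*$, respectively $\Fun^{\mathrm{ex}}(\cC^{\mathrm{op}},-)$, regarded as an operation on presentable stable categories and colimit preserving functors.
    The operation $\widehat{\Phi}$ preserves limits, arrow categories and fully faithful functors.
    Since $\Phi$ preserves colimits, it follows that $\Phi$ preserves Karoubi sequences.
    Consequently, a localising invariant $E$ and a $G$-category $\cC$ give a localising invariant of $G$-categories
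    \[ E_\cC(\cD) = E((\cD \otimes \cC)_{hG}), \]
    which is finitary if $E$ is.

    For a space $X$ with $G$-action we write $\Sp^\omega_X = \colim_X \Sp^\omega$, so that $\Ind(\Sp^\omega_X) \simeq \Fun(X,\Sp)$.
    This construction preserves colimits in $X$, and $E_\cC(\Sp^\omega_{G/H}) \simeq E(\cC_{hH})$.
\end{recollect}

\begin{cons}[$\Nil$-terms]\label{cons:nil}
    A \textit{bimodule} over a $G$-category $\cA$ is a colimit preserving endofunctor $M$ of $\Ind(\cA)$.
    Let $\widehat{\End}(\cA;M)$ be the lax equaliser of $\id$ and $M$, whose objects are pairs $(x, \varphi \colon x \to Mx)$.
    Its mapping spectra are
    \begin{equation}\label{eq:hom_end}
        \hom((x,\varphi),(x',\varphi')) \simeq \fib\big(\varphi'_* - \varphi^* M \colon \hom(x,x') \to \hom(x,Mx')\big).
    \end{equation}
    Let $\End(\cA;M)$ be the full subcategory of pairs with $x \in \cA$.
    These pairs are compact by \eqref{eq:hom_end}.
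    Define $\Nil(\cA;M) \subseteq \End(\cA;M)$ to be the thick subcategory generated by the objects $\triv(x) = (x,0)$.
    The functor $\fgt(x,\varphi) = x$ is a retraction of $\triv$, and we set
    \[ NF(\cA;M) = \cofib\big(F(\Nil(\cA;M)) \xrightarrow{\fgt} F(\cA)\big) \simeq \Sigma \cofib(F(\triv)). \]
    For an exact endofunctor $\alpha$ of $\cC$, the terms in \eqref{eq:KK} are $NE_\alpha(\cC) = NE(\cC;\alpha)$ and $\overline{NE}_\alpha(\cC) = NE(\cC;\alpha^R)$.
\end{cons}

\begin{lem}\label{lem:base_change}
    For $\Phi$ as in Recollections~\ref{rec:equivariant}, there is an equivalence $\Phi \Nil(\cA;M) \simeq \Nil(\Phi\cA; \widehat{\Phi}M)$ compatible with $\triv$.
\end{lem}
\begin{proof}
    The functor $\Ind \Nil(\cA;M) \to \widehat{\End}(\cA;M)$ is fully faithful because $\Nil(\cA;M)$ consists of compact objects.
    Applying $\widehat{\Phi}$ gives a fully faithful functor
    \[ \Ind \Phi\Nil(\cA;M) \to \widehat{\End}(\Phi\cA;\widehat{\Phi}M) \]
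    whose composite with $\Phi(\triv)$ is $\triv$.
    The image of $\Phi(\triv)$ generates $\Phi\Nil(\cA;M)$, as $\Phi$ preserves cofibres.
    So $\Phi\Nil(\cA;M)$ is identified with the thick subcategory generated by the trivial objects.
\end{proof}

\section{The main theorem}

In this section $G$ is a group and $F$ is a localising invariant of $G$-categories.

\subsection{$K$-theory of coequalisers}\label{sec:coequalisers}

Let $\alpha,\beta \colon \cA \to \cB$ be functors of $G$-categories with coequaliser $\cQ$.
The right adjoints $\alpha^R$ and $\beta^R$ preserve colimits, and we denote the units by $\eta_\alpha$ and $\eta_\beta$.

\begin{cons}[Lax coequaliser]
    Let $\cD$ be the partially lax pullback whose objects are $a \in \cA$ and $b \in \cB$ together with a map $\alpha a \oplus \beta a \to b$.
    We write objects in adjoint form as
    \[ d = (a,\ b,\ u \colon a \to \alpha^R b,\ v \colon a \to \beta^R b). \]
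    The objects $P_\cA(x) = (x, \alpha x \oplus \beta x \xrightarrow{\id} \alpha x \oplus \beta x)$ and $P_\cB(y) = (0, 0 \to y)$ corepresent $d \mapsto \hom(x,a)$ and $d \mapsto \hom(y,b)$.
    They are compact generators of the analogous category formed from $\Ind(\cA)$ and $\Ind(\cB)$, which therefore is $\Ind(\cD)$.
    The Karoubi sequence $\cB \to \cD \to \cA$ shows that the two projections induce an equivalence
    \begin{equation}\label{eq:additivity}
        F(\cD) \simeq F(\cA) \oplus F(\cB).
    \end{equation}
    The cofibres of the summand inclusions $P_\cB(\alpha x) \to P_\cA(x) \leftarrow P_\cB(\beta x)$ are
    \[ n_\alpha(x) = (x,\beta x, 0, \eta_\beta) \quad\text{and}\quad n_\beta(x) = (x,\alpha x,\eta_\alpha,0). \]
    Hence, naturally in $d \in \Ind(\cD)$,
    \begin{equation}\label{eq:hom_n}
        \hom(n_\alpha x, d) \simeq \hom(x,\fib u), \qquad \hom(n_\beta x, d) \simeq \hom(x, \fib v).
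    \end{equation}
    Put $n = n_\alpha \oplus n_\beta \colon \cA \oplus \cA \to \cD$, and let $\cN \subseteq \cD$ be the thick subcategory generated by its image.
\end{cons}

\begin{lem}\label{lem:quotient}
    There is an equivalence $\cD/\cN \simeq \cQ$, natural in the diagram $(\alpha,\beta)$.
    The induced map $c \colon \cofib(F(n)) \to F(\cQ)$ identifies with the assembly map.
\end{lem}
\begin{proof}
    The transformations $P_\cB \alpha \to P_\cA \leftarrow P_\cB\beta$ become invertible in $\cD/\cN$, which gives a natural functor $\cQ \to \cD/\cN$.
    After $\Ind$-completion, its right adjoint is the functor from the right orthogonal $\cN^\perp \subseteq \Ind(\cD)$ to the equaliser of $\alpha^R$ and $\beta^R$ which sends $(a,b,u,v)$ to $(b,vu^{-1})$.
    By \eqref{eq:hom_n}, $\cN^\perp$ consists exactly of the objects for which $u$ and $v$ are invertible.
    So this functor is an equivalence.

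    The diagram $(\alpha,\beta)$ is the pushout of
    \[ (\cA \rightrightarrows \cA \oplus \cA) \longleftarrow (0 \rightrightarrows \cA \oplus \cA) \longrightarrow (0 \rightrightarrows \cB), \]
    where the left diagram consists of the two inclusions.
    By \eqref{eq:additivity}, the functor $\cofib(F(n))$ preserves this pushout.
    For each of the three displayed diagrams $n$ is fully faithful by \eqref{eq:hom_n}, so that $c$ is an equivalence.
    Their coequalisers are $\cA$, $\cA \oplus \cA$ and $\cB$.
    By naturality, $c$ is thus the canonical map $F(\cA) \amalg_{F(\cA \oplus \cA)} F(\cB) \to F(\cQ)$, which is the assembly map.
\end{proof}

\begin{lem}\label{lem:kernel}
    \begin{enumerate}
        \item There are fully faithful functors
        \[ J_\alpha \colon \Nil(\cA;\alpha^R\beta) \to \cN \quad\text{and}\quad J_\beta \colon \Nil(\cA;\beta^R\alpha) \to \cN \]
        with $J_\alpha \triv \simeq n_\alpha$ and $J_\beta \triv \simeq n_\beta$.
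        If $\beta$ is fully faithful, their images form a semiorthogonal decomposition of $\cN$.
        \item If $\alpha$ and $\beta$ are pure and $M$ is as in Theorem~\ref{thm:A}, there is an equivalence $J \colon \Nil(\cA \oplus \cA; M) \to \cN$ with $J \triv \simeq n$.
    \end{enumerate}
    The composite of each of these functors with the projection $\cD \to \cA \oplus \cB$ factors through $\fgt$.
\end{lem}
\begin{proof}
    We begin with (2).
    An object $Z$ of $\End(\cA \oplus \cA;M)$ consists of $z = (x,y)$ and maps $\varphi_1 \colon x \to (Mz)_1$ and $\varphi_2 \colon y \to (Mz)_2$.
    The retractions of the units give natural equivalences
    \[ \alpha^R(\beta x \oplus \alpha y) \simeq (Mz)_1 \oplus y, \qquad \beta^R(\beta x \oplus \alpha y) \simeq x \oplus (Mz)_2. \]
    Using them, we define an exact functor to $\cD$ by
    \[ J(Z) = (x \oplus y,\ \beta x \oplus \alpha y,\ \varphi_1 \oplus \id_y,\ \id_x \oplus \varphi_2). \]
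    It satisfies $J \triv \simeq n$.
    Fix $x_0 \in \cA$ and put $Z_0 = \triv(x_0,0)$.
    From \eqref{eq:hom_end} and \eqref{eq:hom_n} we get equivalences
    \[ \hom(Z_0,Z) \simeq \hom(x_0,\fib \varphi_1) \simeq \hom(n_\alpha x_0, JZ), \]
    natural in $Z$.
    By the Yoneda lemma their composite is $\psi \mapsto J(\psi) \circ \varepsilon$, where $\varepsilon \colon n_\alpha x_0 \to JZ_0 \simeq n_\alpha x_0$ is the image of $\id_{Z_0}$.
    The $\cA$-component of $\varepsilon$ is the identity of $x_0$.
    Compatibility with the structure map $v = \eta_\beta$ forces its $\cB$-component to be the identity of $\beta x_0$.
    Thus $\varepsilon$ is invertible, and $J$ induces an equivalence on $\hom(Z_0,Z)$.
    The same holds for $Z_0 = \triv(0,y_0)$ by symmetry.
    These objects generate $\Nil(\cA \oplus \cA;M)$, so $J$ is fully faithful on this category, with image $\cN$.

    For (1), set $J_\alpha(x,\varphi) = (x,\beta x,\varphi,\eta_\beta)$ and $J_\beta(y,\varphi) = (y,\alpha y,\eta_\alpha,\varphi)$.
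    No retraction is needed here, and the argument just given shows that both functors are fully faithful.
    Their images generate $\cN$.
    If $\beta$ is fully faithful, then $\hom(n_\beta y,n_\alpha x) \simeq \hom(y,\fib(\eta_\beta)(x)) \simeq 0$.
    The last assertion of the lemma can be read off from the formulas.
\end{proof}

\begin{thm}\label{thm:coequaliser}
    Theorem~\ref{thm:A} holds for functors of $G$-categories and every localising invariant $F$ of $G$-categories.
\end{thm}
\begin{proof}
    In case (1), let $J$ be the sum of $J_\alpha$ and $J_\beta$, defined on the product of the two $\Nil$-categories.
    In both cases $F(J)$ is an equivalence onto $F(\cN)$ by Lemma~\ref{lem:kernel}.
    Lemma~\ref{lem:quotient} therefore gives a cofibre sequence
    \[ F(\cA \oplus \cA) \oplus \fib(F(\fgt)) \to F(\cD) \to F(\cQ). \]
    The first map is $F(n)$ on the first summand.
    It is null on the second, by \eqref{eq:additivity} and the last assertion of Lemma~\ref{lem:kernel}.
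    Hence $F(\cQ) \simeq \cofib(F(n)) \oplus \Sigma\fib(F(\fgt))$.
    The first summand is included by the assembly map, and the second is the claimed $\Nil$-term.
\end{proof}

\subsection{Representations of quivers}\label{sec:quivers}

\begin{defn}
    A \textit{$G$-quiver} $Q$ is a pair of maps of $G$-sets $s,t \colon Q^1 \to Q^0$.
    Paths are always directed.
    We call $Q$ \textit{thin} if for all vertices $v,w$ there is at most one path from $v$ to $w$, the empty path included.
    The free category on a thin quiver is a poset, also denoted by $Q$.
    Let $\cR(Q)$ be the $G$-category of finitely supported functors $Q \to \Sp^\omega$.
    Regarding $Q^0$ as a quiver without arrows, we put
    \[ NF(Q) = \cofib\big(F(\cR(Q)) \to F(\cR(Q^0))\big). \]
\end{defn}

From now on all quivers are thin.
Restriction makes $NF$ contravariantly functorial in equivariant order preserving maps with finite fibres.
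A functor on $Q$ is freely determined by its values on vertices and arrows.
So if $S_v$ is the functor with value $\bbS$ at $v$ and $0$ elsewhere, then every $Y \colon Q \to \Sp$ satisfies
\begin{equation}\label{eq:hom_simple}
    \hom(S_v,Y) \simeq \fib\Big(Y_v \to \prod_{v \to w} Y_w\Big).
\end{equation}
The $S_v$ generate $\cR(Q)$, as one sees by removing a maximal element of the support.
For finitely supported $Y$ the product in \eqref{eq:hom_simple} is a finite sum, and we obtain
\begin{equation}\label{eq:R_is_nil}
    \cR(Q) \simeq \End(\Sp^\omega_{Q^0}; s_!t^*) = \Nil(\Sp^\omega_{Q^0}; s_!t^*), \qquad (s_!t^*Y)_v = \bigoplus_{v \to w} Y_w.
\end{equation}

For an invariant subset $U \subseteq Q^0$, let $Q[U]$ be the quiver with vertex set $U$ whose arrows are the nonempty paths from $U$ to $U$ with no interior vertex in $U$.
Its poset is the full subposet on $U$.
Let $Q \setminus U$ be obtained from $Q$ by deleting $U$ and all arrows incident to it.

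\begin{prop}\label{prop:deletion}
    Restriction induces an equivalence $NF(Q) \simeq NF(Q[U]) \oplus NF(Q \setminus U)$.
\end{prop}
\begin{proof}
    Extension by zero identifies $\cR(Q \setminus U)$ with the kernel of the restriction $r \colon \cR(Q) \to \cR(Q[U])$.
    We claim that this is a Karoubi sequence.
    The $S_u$ with $u \in U$ generate both the quotient $\cR(Q)/\ker r$ and $\cR(Q[U])$.
    It thus suffices to compare maps into $S_u$ in these two categories.

    Let $B_u$ be the set of vertices which admit a path to $u$ meeting $U$ only in $u$.
    By thinness, the vertices above a given vertex $w$ form a rooted tree.
    Those in $U$ therefore form a disjoint union of posets, each with a least element.
    It follows that the right Kan extension $r_*S_u \colon Q \to \Sp$ is constant with value $\bbS$ on $B_u$ and zero elsewhere.
    It is the filtered colimit of its subfunctors $Y_B$, where $B$ runs through the finite subsets of $B_u$ which contain $u$ and are closed under moving along paths towards $u$.
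    At most one arrow out of a given vertex ends in $B_u$.
    So \eqref{eq:hom_simple} shows that
    \[ \colim_B \hom(X,Y_B) \to \hom(X,r_*S_u) \simeq \hom(rX,S_u) \]
    is an equivalence for $X = S_v$, and hence for all $X \in \cR(Q)$.
    The composite is induced by $r$.
    In particular, the ind-object $(Y_B)_B$ is right orthogonal to $\ker r$.
    The cofibres of the maps $S_u \to Y_B$ lie in $\ker r$, so this ind-object is the localisation of $S_u$.
    The left hand side is therefore the mapping spectrum from $X$ to $S_u$ in the quotient, and the claim follows.

    Restriction to $Q \setminus U$ is a retraction of the extension by zero.
    Hence the two restrictions induce $F(\cR(Q)) \simeq F(\cR(Q[U])) \oplus F(\cR(Q \setminus U))$.
    Now compare with the same equivalence for $Q^0$.
\end{proof}

The \textit{line quiver} $LQ$ has the arrows of $Q$ as vertices and the paths of length two as arrows.
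For an invariant subset $A \subseteq Q^1$, let $Q_A$ be the quiver $(Q^0,A)$.
Let $Q/A$ be the quiver with vertex set $Q^0$ whose arrows are the paths $a_1 \cdots a_m b$, read from left to right, with $m \ge 0$, $a_i \in A$ and $b \notin A$.
All three quivers are thin.

\begin{cor}\label{cor:moves}
    \begin{enumerate}
        \item There is an equivalence $NF(Q) \simeq NF(LQ)$.
        \item Restriction induces an equivalence $NF(Q) \simeq NF(Q_A) \oplus NF(Q/A)$.
    \end{enumerate}
\end{cor}
\begin{proof}
    For (1), subdivide every arrow to get a thin quiver $Q'$ with vertex set $Q^0 \amalg Q^1$.
    Then $Q'[Q^0] = Q$ and $Q'[Q^1] = LQ$, while $Q' \setminus Q^0$ and $Q' \setminus Q^1$ have no arrows.
    Apply Proposition~\ref{prop:deletion} twice.

    For (2), form $Q'$ by adding a vertex $v'$ and an arrow $v' \to v$ for each $v \in Q^0$, and by replacing each arrow $v \to w$ outside $A$ with an arrow $v \to w'$.
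    This quiver is thin.
    We have $Q'[Q^0] = Q$, and $Q' \setminus Q^0$ has no arrows.
    So restriction $NF(Q') \to NF(Q)$ is an equivalence.
    The map $Q' \to Q$ identifying $v'$ with $v$ is a retraction with finite fibres and thus induces the inverse equivalence.
    If $U$ is the set of new vertices, then $Q'[U] = Q/A$ and $Q' \setminus U = Q_A$.
    Proposition~\ref{prop:deletion} now gives the result.
\end{proof}

\subsection{Elimination of arrows}\label{sec:elimination}

A $G$-quiver is \textit{elementary} if its vertices form a single orbit and so do its arrows.
A \textit{line} in $Q$ is a bi-infinite path, up to shifting the parametrisation.
It is \textit{periodic} if some element of $G$ shifts it nontrivially.
We denote the $G$-set of periodic lines by $\Per(Q)$.

\begin{prop}\label{prop:elimination}
    Let $Q$ be countable.
    There is a family of elementary quivers $(Q_i)$, whose vertices are vertices of $Q$ and whose arrows are nonempty paths in $Q$, with the following properties.
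    \begin{enumerate}
        \item For every finitary $F$ there is an equivalence $NF(Q) \simeq \bigoplus_i NF(Q_i)$.
        \item Expanding arrows into paths gives a bijection $\coprod_i \Per(Q_i) \to \Per(Q)$.
    \end{enumerate}
\end{prop}
\begin{proof}
    We may assume that $Q$ has an arrow.
    List the orbits of nonempty paths of $Q$ as $O_1,O_2,\dots$, with every orbit occurring infinitely often.
    Starting from $R_0 = Q$, we define quivers $R_j$ with vertex set $Q^0$ whose arrows are paths of $Q$.
    Let $A_j = O_j \cap R_{j-1}^1$, which is empty or equal to $O_j$, and set $R_j = R_{j-1}/A_j$.
    The order relations of the $R_j$ decrease with $j$.

    We claim that no relation $v < w$ holds in all $R_j$.
    Otherwise choose such a relation for which the path $p$ from $v$ to $w$ in $Q$ is shortest.
    For large $j$, no nonempty proper subpath of $p$ is a path in $R_j$, so $p$ is an arrow of $R_j$.
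    We can take such a $j$ with $p \in O_{j+1}$.
    Then $p \in A_{j+1}$, so $p$ is not a path in $R_{j+1}$.
    This contradiction proves the claim.

    By the claim and \eqref{eq:hom_simple}, for $v \ne w$ the spectrum $\hom_{\cR(R_j)}(S_v,S_w)$ vanishes for large $j$.
    For $v = w$ it is $\bbS$ for all $j$.
    Checking on generators, we see that restriction induces an equivalence $\colim_j \cR(R_j) \simeq \cR(Q^0)$.
    As $F$ is finitary, $\colim_j NF(R_j) \simeq 0$.
    Thus $NF(Q)$ is the colimit of the objects $K_j = \fib(NF(Q) \to NF(R_j))$.
    By Corollary~\ref{cor:moves}, each map $K_{j-1} \to K_j$ is split injective with complement $NF((Q^0,A_j))$.
    We conclude that
    \[ NF(Q) \simeq \bigoplus_{j \ge 1} NF((Q^0,A_j)). \]
    Suppose that $A_j$ is nonempty, and let $U$ be the orbit of its sources.
    Then $(Q^0,A_j) \setminus U$ has no arrows, so the $j$-th summand is $NF((Q^0,A_j)[U])$ by Proposition~\ref{prop:deletion}.
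    If the targets of $A_j$ lie outside $U$, this vanishes and $(Q^0,A_j)$ has no lines.
    Otherwise it is the $\Nil$-term of the elementary quiver $(U,A_j)$.
    We take these elementary quivers as the $Q_i$, which proves (1).

    A periodic line of $R_{j-1}$ either lies in $A_j$, or has infinitely many arrows outside $A_j$ in both directions.
    In the second case it is the expansion of a unique line of $R_j$, obtained by cutting after each such arrow, and this line is periodic.
    So $\Per(R_{j-1}) \cong \Per((Q^0,A_j)) \amalg \Per(R_j)$.
    For (2) it remains to exclude a line of $Q$, shifted forward by some $g \in G$, which comes from a line of every $R_j$.
    The vertex sets of these lines would be decreasing, nonempty and $g$-invariant.
    As the original line has only finitely many vertices modulo $g$, they would contain a common vertex $v$.
    Then $v < gv$ in all $R_j$, against the claim.
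\end{proof}

Let us identify the elementary pieces.
Suppose that $Q$ is elementary, with an arrow $v \to gv$.
By thinness the stabiliser of this arrow is $G_v \cap G_{gv}$.
We define $M_{v,g}$ by the formula in the introduction, and consider the HNN extension
\[ \Gamma_{v,g} = \langle G_v, \theta \mid \theta^{-1}x\theta = g^{-1}xg \text{ for } x \in G_v \cap G_{gv} \rangle. \]
Let $\pi_{v,g} \colon \Gamma_{v,g} \to G$ be the inclusion on $G_v$ and send $\theta$ to $g$.
This homomorphism need not be injective.

\begin{lem}\label{lem:elementary}
    \begin{enumerate}
        \item If $F = E_\cC$, then $NF(Q) \simeq NE(\cC_{hG_v};M_{v,g})$.
        \item If $F \circ (\pi_{v,g})_! \simeq 0$, then $NF(Q) \simeq 0$.
    \end{enumerate}
\end{lem}
\begin{proof}
    For (1), apply Lemma~\ref{lem:base_change} to \eqref{eq:R_is_nil}, first with $- \otimes \cC$ and then with $(-)_{hG}$.
    Evaluation at $v$ identifies the category of equivariant families $(Y_w)_{w \in Q^0}$ in $\Ind(\cC)$ with $\Ind(\cC_{hG_v})$.
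    The arrows out of $v$ form the orbit $G_v/(G_v \cap G_{gv})$, and $Y_{gv} \simeq gY_v$.
    So $s_!t^*$ becomes $M_{v,g}$.

    For (2), abbreviate $\Gamma = \Gamma_{v,g}$ and $\pi = \pi_{v,g}$.
    Let $\widetilde{Q}$ be the Bass-Serre tree of $\Gamma$, regarded as a thin quiver with vertices $\Gamma/G_v$, arrows $\Gamma/(G_v \cap G_{gv})$, and an arrow from $G_v$ to $\theta G_v$.
    Since $\pi$ is injective on $G_v$, left Kan extension along $B\pi$ takes the diagram $\widetilde{Q}^1 \rightrightarrows \widetilde{Q}^0$ to $Q^1 \rightrightarrows Q^0$.
    Hence $\pi_*$ takes the functors $t^*$ and $s^*$ for $\widetilde{Q}$ to those for $Q$, and likewise for the left adjoint $s_!$.
    Lemma~\ref{lem:base_change} gives $\cR(Q) \simeq \pi_!\cR(\widetilde{Q})$, and also $\cR(Q^0) \simeq \pi_!\cR(\widetilde{Q}^0)$.
    So $F$ vanishes on both categories.
\end{proof}

\subsection{$K$-theory of groups acting on trees}\label{sec:trees}

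Let $G$ act on a tree $T$.
The \textit{non-backtracking quiver} $Q_T$ has the segments of length one as vertices and those of length two as arrows.
It is thin because geodesics in $T$ are unique.
Choose an invariant orientation of $T$, with edge set $T^1$ and origin and terminus maps $o,\tau \colon T^1 \to T^0$.
We put
\[ H(T;F) = \cofib\big(F(\tau_!) - F(o_!) \colon F(\Sp^\omega_{T^1}) \to F(\Sp^\omega_{T^0})\big). \]

\begin{prop}\label{prop:tree}
    There is a splitting $F(\Sp^\omega) \simeq H(T;F) \oplus NF(Q_T)$.
\end{prop}
\begin{proof}
    The coequaliser of $\alpha = \tau_!$ and $\beta = o_!$ is $\Sp^\omega_T$.
    As $T$ is contractible, this is $\Sp^\omega$ with the trivial action.
    We have $(\alpha^R\alpha Y)_e = \bigoplus_{\tau(e') = \tau(e)} Y_{e'}$, and the unit includes the summand $e' = e$.
    So $\alpha$ is equivariantly pure, as is $\beta$.

    Index the first copy of $\cA = \Sp^\omega_{T^1}$ in Theorem~\ref{thm:A} by the edges $e$ and the second by their reverses $\bar e$.
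    The entries $\alpha^R\beta$, $M_\alpha$, $M_\beta$ and $\beta^R\alpha$ of $M$ are then sums over the segments of length two of the forms $ee'$, $e\bar e'$, $\bar ee'$ and $\bar e\bar e'$, respectively.
    Thus $M$ is the bimodule $s_!t^*$ of $Q_T$.
    Now use Theorem~\ref{thm:coequaliser} and \eqref{eq:R_is_nil}.
\end{proof}

A \textit{$T$-quiver} is a $G$-quiver whose vertices are segments of $T$ of one common length, with the given action, such that every arrow $I \to I'$ \textit{spans} a longer segment, beginning with $I$ and ending with $I'$.
Gluing segments along a common edge produces a reduced path, hence a geodesic.
Therefore every nonempty path in a $T$-quiver spans a segment, and every line spans an oriented line of $T$.
This has three consequences.
\begin{itemize}
    \item The elementary quivers which Proposition~\ref{prop:elimination} produces from a $T$-quiver are $T$-quivers.
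    \item If all arrows of a $T$-quiver $Q$ span segments of the same length, then $LQ$ is a $T$-quiver whose vertices are these segments.
    This applies to elementary $T$-quivers and to the quivers $L^jQ_T$.
    \item If a $T$-quiver has an arrow $I \to gI$, then $(I,g)$ is a step, since the translates of this arrow under the powers of $g$ form a line.
\end{itemize}
An elementary $T$-quiver with an arrow $I \to gI$ is determined by $(I,g)$, and we denote it by $Q(I,g)$.

\begin{thm}\label{thm:tree}
    Let $G$ and $T$ be countable.
    There is a set $W$ of steps such that every finitary localising invariant $F$ of $G$-categories satisfies
    \[ F(\Sp^\omega) \simeq H(T;F) \oplus \bigoplus_{(I,g) \in W} NF(Q(I,g)). \]
    Moreover, one can arrange either of the following.
    \begin{enumerate}
        \item All segments occurring in $W$ have a prescribed length $k \ge 1$.
        \item If the action is tame, $W$ consists of one step $(I,g_\ell)$ for each orbit of axes $\ell$, where $I \subseteq \ell$ and $G_I = G_\ell$.
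    \end{enumerate}
\end{thm}
\begin{proof}
    By Proposition~\ref{prop:tree} we have to decompose $NF(Q_T)$.
    Corollary~\ref{cor:moves} identifies it with $NF(L^{k-1}Q_T)$, and applying Proposition~\ref{prop:elimination} to this quiver proves (1).

    For (2), call an elementary quiver \textit{linear} if every vertex has exactly one incoming and one outgoing arrow.
    We build a forest of elementary $T$-quivers.
    Its roots are the pieces of $Q_T$ given by Proposition~\ref{prop:elimination}.
    A linear quiver is a leaf, and the children of a nonlinear quiver $Q$ are the pieces of $LQ$.

    This forest has no infinite branch.
    Suppose that $Q_1,Q_2,\dots$ were one, and let $I_j$ be a vertex of $Q_j$.
    The group $G_{I_j}$ acts transitively on the arrows leaving $I_j$ and on those entering it.
    As $Q_j$ is not linear, one of these sets has more than one element.
    So some arrow at $I_j$ spans a segment $I_{j+1} \supseteq I_j$ with $G_{I_{j+1}} \subsetneq G_{I_j}$.
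    The arrows of $Q_j$ form a single orbit, which is the vertex set of $Q_{j+1}$.
    Thus $I_{j+1}$ is a vertex of $Q_{j+1}$ and we can continue indefinitely, contradicting tameness.

    Periodic lines of $Q$ and of $LQ$ are in bijection.
    This bijection and the one in Proposition~\ref{prop:elimination} are equivariant and preserve the line spanned in $T$.
    By well-founded induction over the forest, Corollary~\ref{cor:moves} and Proposition~\ref{prop:elimination} now give
    \[ NF(Q_T) \simeq \bigoplus_{Q \text{ leaf}} NF(Q) \quad\text{and}\quad \Ax(T) = \Per(Q_T) \cong \coprod_{Q \text{ leaf}} \Per(Q). \]
    A leaf $Q$ is a disjoint union of lines, which are periodic and form one orbit.
    Hence the leaves correspond bijectively to the orbits of axes.
    Let $\ell$ be the axis spanned by a component of $Q$.
    By equivariance, the stabiliser of this component is $G_\ell \rtimes \langle g_\ell\rangle$.
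    It acts transitively on the vertices of the component, which are segments of $\ell$.
    So such a vertex $I$ has stabiliser $G_\ell$ and successor $g_\ell I$, which means that $Q = Q(I,g_\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
    Apply Theorem~\ref{thm:tree} to $F = E_\cC$, and identify the summands by Lemma~\ref{lem:elementary}.
    In the tame case $G_I = G_{g_\ell I} = G_\ell$, so $M_{I,g_\ell}$ is the automorphism induced by $g_\ell$.
\end{proof}

\begin{cor}\label{cor:vanishing}
    Let $W$ and $F$ be as in Theorem~\ref{thm:tree}.
    Suppose that $F \circ \pi_! \simeq 0$ whenever $\pi$ is the inclusion of a vertex stabiliser or one of the maps $\pi_{I,g}$ with $(I,g) \in W$.
    Then $F(\Sp^\omega) \simeq 0$.
\end{cor}
\begin{proof}
    The categories $\Sp^\omega_{T^0}$ and $\Sp^\omega_{T^1}$ are sums of categories induced from vertex stabilisers, so $H(T;F) \simeq 0$.
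    The other summands vanish by Lemma~\ref{lem:elementary}.
\end{proof}

\section{The Farrell-Jones conjecture}\label{sec:FJ}

\begin{recollect}[Assembly maps]\label{rec:FJ}
    For a family $\cF$ of subgroups of $G$, let $Y = \coprod_{H \in \cF} G/H$.
    The realisation of $Y^{\bullet+1}$ is a classifying space for $\cF$, so
    \[ \Wh^G_\cF(\cC) = \cofib\big( |K_\cC(\Sp^\omega_{Y^{\bullet+1}})| \to K(\cC_{hG}) \big) \]
    is the cofibre of the assembly map for $\cF$.
    As a functor of $\cC$, it is a finitary localising invariant of $G$-categories.
    We say that $G$ \textit{satisfies the conjecture relative to $\cF$} if this functor vanishes.
    If no family is named, we mean the virtually cyclic subgroups.

    For $\pi \colon H \to G$, let $\pi^*\cF$ consist of the subgroups with image in $\cF$.
    The projection formula gives
    \begin{equation}\label{eq:wh_induction}
        \Wh^G_\cF(\pi_!\cD \otimes \cC) \simeq \Wh^H_{\pi^*\cF}(\cD \otimes \pi^*\cC).
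    \end{equation}
    The conjecture passes to subgroups and finite products.
    By the transitivity principle, it also implies the conjecture relative to any larger family.
    Thus \eqref{eq:wh_induction} vanishes if $H$ satisfies the conjecture and $\cF$ contains the virtually cyclic subgroups.

    A group $G$ lies in $\FJ$ if $G \wr \Sigma_n = G^n \rtimes \Sigma_n$ satisfies the conjecture for all $n$.
    We use the following results of \cite{BKW21}; see also \cite{Luc25} for these and for the formal properties above.
    \begin{itemize}
        \item Hyperbolic groups, virtually solvable groups and subgroups of $\GL_m(\bbQ)$ lie in $\FJ$.
        \item The class $\FJ$ is closed under subgroups and under directed colimits with arbitrary structure maps.
        \item (Extension property.) Let $\rho \colon G \to S$ be a homomorphism with $S \in \FJ$. If $\rho^{-1}(V) \in \FJ$ for all virtually cyclic $V \le S$, then $G \in \FJ$.
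    \end{itemize}
\end{recollect}

\subsection{Reduction to HNN extensions}

To handle wreath products, we use that tensor powers preserve Karoubi sequences up to induced categories.
The same idea appears in the work of Hilman-Ramzi on norms of localising motives \cite{HR26}.

\begin{prop}\label{prop:reduction}
    Let $G$, $T$ and $W$ be as in Theorem~\ref{thm:tree}.
    If the vertex stabilisers and the groups $\Gamma_{I,g}$ for $(I,g) \in W$ lie in $\FJ$, then so does $G$.
\end{prop}
\begin{proof}
    We show by induction on $n \ge 1$ that $G \wr \Sigma_n$ satisfies the conjecture.
    Fix a $(G \wr \Sigma_n)$-category $\cC$, and for a $G$-category $\cD$ put
    \[ F(\cD) = \Wh^{G \wr \Sigma_n}(\cD^{\otimes n} \otimes \cC). \]
    This functor preserves zero objects and filtered colimits.
    We claim that it is localising.

    Let $\cA \to \cB \to \cB/\cA$ be a Karoubi sequence.
    For $S \subseteq \{1,\dots,n\}$, let $\cB_S \subseteq \cB^{\otimes n}$ be the thick subcategory generated by the tensors whose factors indexed by $S$ lie in $\cA$.
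    Let $\cB_i$ be generated by all $\cB_S$ with $|S| = i$.
    Then $\cB_n \simeq \cA^{\otimes n}$ and $\cB^{\otimes n}/\cB_1 \simeq (\cB/\cA)^{\otimes n}$.
    So it suffices to show that $\Wh^{G \wr \Sigma_n}(- \otimes \cC)$ vanishes on $\cB_i/\cB_{i+1}$ for $0 < i < n$.

    Let $X \in \cB_S$ with $|S| = i$, and let $X \to X'$ be obtained by localising $\Ind(\cB)$ onto $\cA^\perp$ in every factor outside $S$.
    The fibre of this map lies in $\Ind(\cB_{i+1})$, and $X'$ is right orthogonal to $\cB_{S'}$ whenever $S' \not\subseteq S$.
    Hence $X'$ is the localisation of $X$ away from $\cB_{i+1}$, and the images of the different $\cB_S$ in $\cB_i/\cB_{i+1}$ are mutually orthogonal.
    These images generate and are permuted transitively.
    So $\cB_i/\cB_{i+1}$ is induced from $(G \wr \Sigma_i) \times (G \wr \Sigma_{n-i})$.
    This group satisfies the conjecture by induction, and \eqref{eq:wh_induction} proves the claim.

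    For $\pi \colon H \to G$, the canonical functor $(\pi \wr \Sigma_n)_!(\cD^{\otimes n}) \to (\pi_!\cD)^{\otimes n}$ is an equivalence.
    Indeed, this can be checked after restricting to $G^n$, where it holds because $\otimes$ preserves colimits in each variable.
    By \eqref{eq:wh_induction} we get $F \circ \pi_! \simeq 0$ whenever $H \in \FJ$.
    Corollary~\ref{cor:vanishing} now shows that $\Wh^{G \wr \Sigma_n}(\cC) \simeq F(\Sp^\omega) \simeq 0$.
\end{proof}

\begin{rmk}\label{rmk:countable}
    Every group is the directed union of its countable subgroups, and a countable group acting on a tree preserves a countable subtree.
    All hypotheses on stabilisers used below, as well as tameness, pass to subgroups and invariant subtrees.
    When proving membership in $\FJ$ we may therefore assume that $G$ and $T$ are countable.
\end{rmk}

\subsection{HNN extensions of polycyclic groups}

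We write $h(P)$ for the Hirsch length of a virtually polycyclic group $P$.
Consider an HNN extension $\Gamma = \langle P,\theta \mid \theta^{-1}x\theta = \phi(x),\ x \in P_1 \rangle$, where $\phi \colon P_1 \to P_2$ is an isomorphism between subgroups of $P$.
The affine representation in the next lemma follows the idea used for abelian groups in \cite{GMR15}.

\begin{lem}\label{lem:representation}
    Suppose that $P$ is virtually polycyclic and that $P_1$ and $P_2$ have finite index.
    \begin{enumerate}
        \item If $P$ is virtually $\bbZ^h$, there is a homomorphism $\rho \colon \Gamma \to \bbQ^h \rtimes \GL_h(\bbQ)$ which embeds a finite index subgroup of $P$ in $\bbQ^h$.
        \item If $h(P) \ge 2$, there is a homomorphism $\rho \colon \Gamma \to \GL_m(\bbQ)$ for some $m$ with $h(\rho(P)) \ge 2$.
    \end{enumerate}
\end{lem}
\begin{proof}
    The group $\Gamma$ commensurates $P$, so conjugation defines a homomorphism $\lambda \colon \Gamma \to \Comm(P)$ to the abstract commensurator.

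    For (1), let $A \le P$ be normal, free abelian and of finite index.
    Put $U = A \otimes \bbQ$, so that $\Comm(P) = \GL(U)$.
    Restriction $H^1(P;U) \to \mathrm{Hom}(A,U)^P$ is bijective, since $P/A$ is finite and $U$ is rational.
    So the inclusion $A \to U$ extends to a cocycle, that is, to a homomorphism $\rho_0 \colon P \to U \rtimes \GL(U)$ with linear part $\lambda$.
    The homomorphisms $x \mapsto \lambda(\theta)^{-1}\rho_0(x)\lambda(\theta)$ and $x \mapsto \rho_0(\phi(x))$ on $P_1$ have the same linear part, and they agree on $A \cap \phi^{-1}(A)$.
    With rational coefficients, restriction to a finite index subgroup is injective on $H^1$.
    So conjugating the first homomorphism by some translation $w$ gives the second.
    Extend $\rho_0$ by $\rho(\theta) = \lambda(\theta)w$.

    For virtually abelian $P$, (2) follows from (1).
    Otherwise we use Studenmund's theorem that the abstract commensurator of a virtually polycyclic group is the group of $\bbQ$-points of a linear algebraic group over $\bbQ$ \cite[Theorem 1.1 and the remarks following it]{Stu15}.
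    Thus $\Comm(P) \le \GL_m(\bbQ)$, and we take $\rho = \lambda$.
    Every element of $Z = P \cap \ker\lambda$ centralises a finite index subgroup of $P$.
    As $Z$ is finitely generated, a single finite index subgroup $P'$ centralises all of it.
    If $P/Z$ were virtually cyclic, then $P'$ would be virtually cyclic modulo its centre, and hence virtually abelian.
    So $h(P/Z) \ge 2$.
\end{proof}

\begin{prop}\label{prop:polycyclic}
    Every HNN extension of a locally virtually polycyclic group lies in $\FJ$.
\end{prop}
\begin{proof}
    The group $\Gamma$ is the directed colimit of the HNN extensions of the finitely generated subgroups $P' \le P$ along the restrictions of $\phi$ to $P' \cap \phi^{-1}(P')$.
    We may thus assume that $P$ is virtually polycyclic, and we induct on $h = h(P)$.
    If the proposition holds up to Hirsch length $j$, then Proposition~\ref{prop:reduction} with $k = 1$ and Remark~\ref{rmk:countable} give the following.
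    \begin{quote}
        $(*_j)$ A group acting on a tree lies in $\FJ$ if its vertex stabilisers do and its edge stabilisers are virtually polycyclic of Hirsch length at most $j$.
    \end{quote}
    For $h = 0$ the group $\Gamma$ is finitely generated and virtually free, hence hyperbolic.
    Let $h \ge 1$.
    If $h(P_1) < h$, apply $(*_{h-1})$ to the Bass-Serre tree of $\Gamma$.
    Otherwise $P_1$ and $P_2$ have finite index.
    Take $\rho$ from Lemma~\ref{lem:representation}, using part (1) if $h = 1$ and part (2) if $h \ge 2$.
    Its target lies in $\FJ$.
    By the extension property, it remains to treat $L = \rho^{-1}(V)$ for a virtually cyclic subgroup $V$.
    We let $L$ act on the Bass-Serre tree of $\Gamma$.

    If $h \ge 2$, then $\ker\rho$ meets each conjugate of $P$ in a subgroup of Hirsch length at most $h-2$.
    The stabilisers in $L$ therefore have Hirsch length at most $h-1$, and $(*_{h-1})$ applies.

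    Let $h = 1$.
    The stabilisers in $L$ are all commensurable with $L \cap P$.
    If they are finite, we apply $(*_0)$.
    If not, there is $z \in L \cap P$ such that $\rho(z)$ is a nontrivial translation.
    The translations in $V$ form an infinite cyclic normal subgroup, so every conjugate of $\rho(z)$ in $V$ equals $\rho(z)^{\pm 1}$.
    For $\gamma \in L$ there are nonzero integers $a,b$ with $\gamma z^a \gamma^{-1} = z^b$, and applying $\rho$ shows that $b = \pm a$.
    Hence every finitely generated subgroup $L_0 \le L$ containing $z$ normalises $Z = \langle z^N \rangle$ for some $N \ge 1$.
    The quotient $L_0/Z$ acts with finite stabilisers on the nonempty subtree fixed by $Z$, so it lies in $\FJ$ by $(*_0)$.
    Preimages in $L_0$ of virtually cyclic subgroups of $L_0/Z$ are virtually polycyclic.
    The extension property gives $L_0 \in \FJ$, and passing to the colimit gives $L \in \FJ$.
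\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
    By Remark~\ref{rmk:countable} we may assume that $G$ and $T$ are countable.
    In case (1), choose $W$ with segments of length $k$.
    Each $\Gamma_{I,g}$ is an HNN extension of $G_I$ and lies in $\FJ$ by Proposition~\ref{prop:polycyclic}.
    In case (2), choose $W$ as in Theorem~\ref{thm:tree}(2).
    Then $\Gamma_{I,g_\ell} \cong G_\ell \rtimes \langle g_\ell \rangle$ is the stabiliser of an axis.
    In both cases Proposition~\ref{prop:reduction} applies.
\end{proof}

\begin{cor}\label{cor:relative}
    Let a countable group $G$ act on a tree such that, for some $k$, all segments of length $k$ have locally virtually polycyclic stabilisers.
    Then $G$ satisfies the conjecture relative to the family $\cF$ generated by the vertex stabilisers and the virtually cyclic subgroups.
\end{cor}
\begin{proof}
    Pass to a countable invariant subtree, choose $W$ with segments of length $k$, and let $F = \Wh^G_\cF(- \otimes \cC)$.
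    By \eqref{eq:wh_induction}, $F \circ \pi_!$ vanishes for inclusions of vertex stabilisers, since these lie in $\cF$.
    It vanishes for the maps $\pi_{I,g}$ by Proposition~\ref{prop:polycyclic}.
    Now apply Corollary~\ref{cor:vanishing}.
\end{proof}

The transitivity principle holds for each coefficient category separately.
So for $G$ as in the corollary, the assembly map for the virtually cyclic subgroups with given coefficients is an equivalence as soon as it is one for all subgroups of vertex stabilisers.

\section{Applications and Examples}\label{sec:examples}

\subsection{$K$-theory of amalgams}

\begin{example}[Purity on one side]\label{ex:sharp}
    Let $\alpha \colon \cC \oplus \cC \to \cC$ be the sum functor, which is pure, and let $\beta = 0$.
    The coequaliser is zero, whereas $\cofib(E(\alpha) - E(\beta)) \simeq \Sigma E(\cC)$.
    So the assembly map is not split injective unless $E(\cC) \simeq 0$.
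\end{example}

\begin{example}[Tame actions]\label{ex:tame}
    An action is tame if the segments of some fixed length have finite stabilisers.
    It is also tame if $G$ is linear over a field and the edge stabilisers are Zariski closed in $G$, since descending chains of closed subsets stabilise.

    For a third class, let $G = A *_C B$ be countable, where $C \cong \bbZ^r$ is closed under taking roots in both $A$ and $B$.
    Let $e$ be an edge of a segment $I$, and suppose that a nonzero power of $x \in G_e$ fixes $I$.
    Moving outward from $e$ one edge at a time shows that $x$ fixes $I$.
    So $G_I$ is a direct summand of $G_e \cong \bbZ^r$, and the action is tame.
    It fails to be acylindrical whenever some nontrivial element of $C$ commutes with an element of $A \setminus C$ and with one of $B \setminus C$.
    For every ring spectrum $R$, Theorem~\ref{thm:B} gives
    \[ K(R[G]) \simeq \big(K(R[A]) \amalg_{K(R[C])} K(R[B])\big) \oplus \bigoplus_{\ell \in \Ax(T)/G} NK_{g_\ell}(R[G_\ell]), \]
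    where each $G_\ell$ is free abelian of rank at most $r$.
\end{example}

\subsection{$A$-theory of graphs of spaces}

Write $\mathbb{A}(X) = K(\Sp^\omega_X)$ for nonconnective $A$-theory.
For a selfequivalence $g$ of $X$, let $N\mathbb{A}_g(X) = NK_g(\Sp^\omega_X)$ be the $\Nil$-term which occurs in the $A$-theory of its mapping torus \cite{KK24}.

\begin{cor}
    Let a countable group $G$ act tamely on a countable tree $T$, and let $X$ be a space with $G$-action.
    Then
    \[ \mathbb{A}(X_{hG}) \simeq \cofib\Big( \bigoplus_{e \in T^1/G} \mathbb{A}(X_{hG_e}) \to \bigoplus_{v \in T^0/G} \mathbb{A}(X_{hG_v}) \Big) \oplus \bigoplus_{\ell \in \Ax(T)/G} N\mathbb{A}_{g_\ell}(X_{hG_\ell}). \]
\end{cor}
\begin{proof}
    Take $E = K$ and $\cC = \Sp^\omega_X$ in Theorem~\ref{thm:B}, and use $\cC_{hH} \simeq \Sp^\omega_{X_{hH}}$.
\end{proof}

\subsection{An embedding theorem}

Theorem~\ref{thm:C} allows us to carry out the construction of Higman-Neumann-Neumann \cite{HNN49} inside $\FJ$.

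\begin{cor}
    Every torsion-free group in $\FJ$ embeds in a torsion-free group in $\FJ$ in which all nontrivial elements are conjugate.
\end{cor}
\begin{proof}
    Given a torsion-free group $G_j \in \FJ$, form $G_{j+1}$ by adding, for each pair of nontrivial elements, a stable letter conjugating the first to the second.
    This group contains $G_j$ and is torsion-free.
    It acts on a tree with vertex stabilisers conjugate to $G_j$ and infinite cyclic edge stabilisers, so it lies in $\FJ$ by Theorem~\ref{thm:C}.
    Starting from the given group, the union of the $G_j$ has the required properties.
\end{proof}

\end{document}
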